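# One ground state against many bubbles: infinitely many solutions of the Brezis–Nirenberg problem on every domain in dimensions four and five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pistoia, Rago and Vaira constructed solutions of the Brezis–Nirenberg problem with one positive peak and many negative peaks near the boundary. Their construction needs the five-dimensional ball and a parameter $\lambda$ that is small in terms of the number of peaks. We remove both the symmetry and the smallness. On every smooth bounded domain of $\mathbb R^4$ or $\mathbb R^5$, and for every $\lambda\in(0,\lambda_1)$, we find solutions consisting of a ground state minus an unbounded number of bubbles that approach the boundary. In particular, the problem has infinitely many solutions. The same holds in $\mathbb R^3$ under the Brezis–Nirenberg condition $S_\lambda<S$.

## 1. Introduction

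Let $\Omega\subset\mathbb R^N$ be a smooth bounded domain, $p=\frac{N+2}{N-2}$, $2^*=p+1$ and $0<\lambda<\lambda_1(\Omega)$. We study

$$-\Delta u=\lambda u+|u|^{p-1}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega, \tag{1.1}$$

whose energy is $J(u)=\frac12\int(|\nabla u|^2-\lambda u^2)-\frac1{2^*}\int|u|^{2^*}$. Put $m=\frac{N-2}2$. The bubbles are

$$U_{\delta,x}(y)=(N(N-2))^{m/2}\,\delta^m(\delta^2+|y-x|^2)^{-m},$$

and $PU_{\delta,x}$ is the projection of $U_{\delta,x}$ on $H^1_0(\Omega)$.

Let $S$ be the Sobolev constant, and let $S_\lambda$ be the infimum of $\int(|\nabla u|^2-\lambda u^2)$ over $u\in H^1_0(\Omega)$ with $\|u\|_{2^*}=1$. Set

$$\Lambda=S^{N/2}=\int_{\mathbb R^N}U_{\delta,x}^{2^*},\qquad \Lambda_0=S_\lambda^{N/2}.$$

By [BN], $S_\lambda<S$ for all $\lambda\in(0,\lambda_1)$ if $N\ge4$, and for $\lambda$ in an interval $(\lambda_*,\lambda_1)$ if $N=3$. In these cases there is a *ground state*, that is, a positive solution $u_0$ with $\int u_0^{2^*}=\Lambda_0$.

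### Previous results

Pistoia, Rago and Vaira [PRV, Theorem 1.1] treat the unit ball of $\mathbb R^5$. For each $k\ge2$ and $\lambda<\lambda_0(k)$ they find a solution with a positive bubble at the centre and $k$ negative bubbles on a regular polygon at distance $O(1/k)$ from the boundary. They show that its nodal set reaches the boundary if $k\le6$, and that for $N\ge6$ the configuration does not exist when $k$ is large. They conjecture that such solutions exist in every domain of $\mathbb R^5$. Other multi-bubble solutions are known for $\lambda$ close to $0$ [MP, PRV2, Pol] or close to an eigenvalue [LVWW].

For a fixed $\lambda$ and a general domain, (1.1) has infinitely many solutions if $N\ge7$ [DS, SZ]. For $N=4,5$ and $0<\lambda<\lambda_1$, the best general result I know gives $\lfloor(N+2)/2\rfloor$ pairs of solutions [CW]; see the recent account in [HLWW].

In low dimensions, infinitely many solutions were known under symmetry assumptions. This is due to Fortunato and Jannelli [FJ] for $N\ge4$, and to Sun, Wei and Yang [SWY] for the ball of $\mathbb R^3$. The latter ask whether the same holds in all strictly star-shaped domains of $\mathbb R^3$.

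### New results

**Theorem 1.** *Let $N\in\{3,4,5\}$, let $\Omega$ be any smooth bounded domain, and let $0<\lambda<\lambda_1$. If $N=3$, assume $S_\lambda<S$. Then (1.1) has infinitely many sign-changing solutions.*

*More precisely, for every sufficiently large power of two $k$ there are a sign-changing solution $u_k$ and an integer $n_k\le k$ with the following properties.*

1. *We have $n_k\to\infty$. Along a subsequence, for some ground state $u_0$ and suitable $\delta_j,x_j$ depending on $k$,*
$$\Big\|u_k-u_0+\sum_{j=1}^{n_k}PU_{\delta_j,x_j}\Big\|_{H^1_0}\to0 .$$
2. *The energy satisfies $0<NJ(u_k)-\Lambda_0-n_k\Lambda\le Ck^{1-N}$.*
3. *The set $\{u_k<0\}$ contains the $x_j$ and lies within distance $Ck^{-(N-1)/N}$ of $\partial\Omega$.*
4. *$u_k$ has exactly one positive nodal domain, and the closure of its nodal set meets $\partial\Omega$.*

In the ball we can prescribe the number of bubbles and obtain the exact rates.

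**Theorem 2.** *Let $\Omega$ be the unit ball, $N\in\{4,5\}$ and $0<\lambda<\lambda_1$. For every integer $k\ge k_0(\lambda)$ there is a solution as in Theorem 1 with $n_k=k$. The points $x_j$ form a regular $k$-gon, and*

$$1-|x_j|\asymp k^{-1},\qquad \delta_j\asymp k^{-2(N-1)/(N-2)}.$$

Theorem 1 also answers the question of [SWY] for $\lambda\in(\lambda_*,\lambda_1)$, without star-shapedness.

Our limit is $k\to\infty$ at fixed $\lambda$, whereas [PRV] take $\lambda\to0$ at fixed $k$. We do not prove their conjecture in its literal form, which concerns the latter limit and asks for every large number of peaks and the rate $1/k$.

### Method

We use a dual functional and allow negative sources only in a collar of $\partial\Omega$. A linking argument with $k$ bubbles gives a level slightly above $(\Lambda_0+k\Lambda)/N$. Compactness may fail there, but each lost bubble removes exactly $\Lambda/N$, so the small positive excess survives in the weak limit. Sections 3 and 4 give estimates that are uniform in the number of bubbles, and these show that the weak limit solves (1.1).

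Several ideas are borrowed.

- The configuration comes from [PRV].
- The use of the number of bubbles as a parameter is due to Wei–Yan and del Pino–Musso–Pacard–Pistoia.
- The attraction between many bubbles was exploited by Bahri–Coron.
- Duality for (1.1) goes back to Ambrosetti–Struwe, and penalization to del Pino–Felmer.
- Section 3 uses moving spheres in integral form (Li–Zhu, Chen–Li–Ou), and Section 4 follows Schoen's blow-up analysis.
- The binary-tree count in Section 5 is modelled on Gromov's proof of the waist theorem.

## 2. Notation and tools

Fix $\Omega$ and $\lambda$ as in Theorem 1. Constants $c,C>0$ do not depend on $k$ unless we say so.

Let $d$ be the distance to $\partial\Omega$, $\nu$ the outer normal, and $\pi$ the nearest-point projection onto $\partial\Omega$, defined near $\partial\Omega$. Let $\Gamma$ be the fundamental solution of $-\Delta$. The Dirichlet Green operators of $-\Delta-\lambda$ and $-\Delta$ are $\mathcal G$ and $\mathcal G_0$, with kernels $G\ge G_0$.

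Fix a nonzero $0\le\psi\in C_c^\infty(\Omega)$ and put $\phi=\mathcal G\psi$, so that $\phi\asymp d$. With $q=1+\frac1p$, define

$$M(f)=\int|f|^q,\qquad Q(f,g)=\int f\,\mathcal Gg,\qquad Q(f)=Q(f,f),\qquad L(f)=\int f\phi .$$

The Sobolev inequalities have the dual forms

$$Q(f)\le M(f)\big(M(f)/\Lambda_0\big)^{2/N},\qquad \int f\,\Gamma*f\le M(f)\big(M(f)/\Lambda\big)^{2/N}. \tag{2.1}$$

The operator $\mathcal G-\mathcal G_0=\lambda\mathcal G_0\mathcal G:L^q\to L^{2^*}$ is compact. Hence

$$f_i\rightharpoonup0\text{ in }L^q\quad\Longrightarrow\quad Q(f_i)\le M(f_i)\big(M(f_i)/\Lambda\big)^{2/N}+o(1). \tag{2.2}$$

For a bubble of scale $\delta$ we write $\kappa=\delta^m$, so that $\int U_{\delta,x}^p=c\kappa$. Let $\gamma=\frac74$ if $N=3,4$, and $\gamma=\frac43$ if $N=5$. As $\kappa\to0$,

$$\int_\Omega U_{\delta,x}^2\le C\kappa^\gamma,\qquad \kappa^\gamma=o\big(\kappa t+\kappa^2t^{2-N}\big)\ \text{ uniformly in }t>0. \tag{2.3}$$

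The second relation holds because $\kappa t+\kappa^2t^{2-N}\ge\kappa^{N/(N-1)}$ and $\gamma>\frac N{N-1}$. This is the essential use of $N\le5$.

We quote the following results.

**(T1)** [Z] We have $G(x,y)\asymp|x-y|^{2-N}\min\{1,d(x)d(y)|x-y|^{-2}\}$. Hence $G(x,y)\ge c\,d(x)d(y)$, and $-\partial_\nu G(z,y)\asymp d(y)|z-y|^{-N}$ for $z\in\partial\Omega$. We also use the classical bounds $|\nabla_x^iG_0|\le C|x-y|^{2-N-i}$ for $i=1,2$.

**(T2)** [CGS] Every positive solution of $-\Delta U=U^p$ in $\mathbb R^N$ is a bubble.

**(T3)** [BE] For $V\in\dot H^1(\mathbb R^N)$ there are a bubble $U$ and $t\in\mathbb R$ with $\|\nabla(V-tU)\|_2^2\le C(\|\nabla V\|_2^2-S\|V\|_{2^*}^2)$.

**(T4)** [CFM, FG] If $0\le V\in\dot H^1(\mathbb R^N)$ and $\frac12\Lambda\le\|\nabla V\|_2^2\le\frac32\Lambda$, there is a bubble $U$ with $\|\nabla(V-U)\|_2\le C\|\Delta V+V^p\|_q$.

**(T5)** [CL, LZ] If $w>0$ solves $-\Delta w=w^p+\lambda w$ in $B_{3R}$ and $\max_{\bar B_R}w\ge1$, then $\max_{\bar B_R}w\cdot\min_{\bar B_{2R}}w\le CR^{2-N}$. This is Schoen's Harnack inequality. It holds for nonlinearities $f$ such that $s^{-p}f(s)$ is nonincreasing and has a positive limit at infinity.

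**(T6)** [So] Along a subsequence, a bounded sequence in $\dot H^1(\mathbb R^N)$ is a sum of asymptotically orthogonal rescaled profiles $Z^l$, plus a remainder tending to $0$ in $L^{2^*}$. Each profile is a weak limit of translates and dilates of the sequence, and $\sum_l\|\nabla Z^l\|_2^2<\infty$.

Given constants $c_1,C_1>0$, we call $b\in C^1(\bar\Omega)$ a *background* if

$$c_1d\le b\le C_1d,\qquad|\Delta b|\le C_1d. \tag{2.4}$$

Backgrounds are bounded in $C^{1,1/2}(\bar\Omega)$. Near $\partial\Omega$ they satisfy

$$\nabla b=\beta\,\nabla d+O(d),\qquad \beta(x):=|\partial_\nu b|(\pi(x))\in[c_1,C_1]. \tag{2.5}$$

To see this, split $\Delta b$ into its parts inside and outside $B_{2d(x)}(x)$. By (T1), the potential of the first part has gradient $O(d(x)^2)$. The potential of the second has bounded Hessian on the segment $[x,\pi(x)]$.

## 3. Confinement to the boundary

**Lemma 3.** *Let $t_0>0$ be small in terms of $\Omega,\lambda,c_1,C_1$, and let $A=\{x\in\Omega:d(x)<t_0\}$. Suppose that $b$ is a background, $g\in L^q$, and*

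$$v=\mathcal Gg,\qquad w=v-b,\qquad g=1_A\,w_+^p. \tag{3.1}$$

*If $L=L(g)$ is small enough, then $\{w>0\}\subset\{d\le CL^{1/N}\}$. In particular $g=w_+^p$ in all of $\Omega$.*

*Proof.* By the Brezis–Kato theorem, $v\in C^1(\bar\Omega)$. For small $L$, (T1) gives $v<b$ on $\{d\ge2t_0\}$. We may assume $\{w>0\}\neq\emptyset$. Put $\tau=\sup_{\{w>0\}}d\le2t_0$, and choose $\bar x\in\overline{\{w>0\}}$ with $d(\bar x)=\tau$.

Suppose $L\le\eta\tau^N$. We reach a contradiction by choosing first $K$ large, then $\theta$ small, and then $\eta,t_0$ small.

*Localization.* Let $B=B_{\tau/2}(\bar x)$ and $B'=B_{\tau/4}(\bar x)$. Put $F=1_B(g+\lambda w_+)$ and $V=\Gamma*F$. By (T1), $\int_BG(x,y)\,dx\le C\tau d(y)$. Therefore

$$\int_Bv\le C\tau L,\qquad\int F\le CL/\tau,\qquad\int_BV\le C\tau L .$$

In $B$ we have $-\Delta(v-V)=\lambda\min(v,b)=O(\tau)$. Interior estimates give

$$\tau^{-1}|v-V|+|\nabla(v-V)|\le C(\eta+\tau^2)\quad\text{in }B'. \tag{3.2}$$

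Write $w=V-\tilde b$, where $\tilde b=b-(v-V)$.

*The spheres.* Let $\mathbf n=\nabla d(\bar x)$. Consider centres $z\in B_{\theta\tau}(\bar x+K\tau\mathbf n)$ and radii $\rho\le(K+3\theta)\tau$. By (2.5) and (3.2), for $y\in B'$ we have $(y-z)\cdot\nabla d\le-K\tau/2$ and

$$m\tilde b+(y-z)\cdot\nabla\tilde b\le\tau\big[C-\tfrac12c_1K+CK(\eta+\tau)\big]<0 .$$

Thus both $d$ and $|y-z|^m\tilde b$ decrease strictly along rays from $z$ inside $B'$.

The ball $B_{2K\tau}(\bar x+2K\tau\mathbf n)$ lies in $\{d>\tau\}$, so $F$ vanishes on it. This has two consequences.

- $F=0$ in $B_\rho(z)$ when $\rho\le(K-\theta)\tau$.
- For small $\theta$, if $y\in B_\rho(z)$ and $F(y)>0$, then $y$ and its inverse $y^*$ with respect to $\partial B_\rho(z)$ both lie in $B'$.

Put $f_\rho(y)=(\rho/|y-z|)^{N-2}f(y^*)$ and $F^\rho(y)=(\rho/|y-z|)^{N+2}F(y^*)$. At points of $B_\rho(z)$ where $F>0$, the monotonicity above gives $\tilde b_\rho<\tilde b$ and

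$$F^\rho\ge1_A(V_\rho-\tilde b_\rho)_+^p+\lambda(V_\rho-\tilde b_\rho)_+ .$$

At such points, $V_\rho\ge V$ therefore implies $F^\rho>F$. In any case $F-F^\rho\le C_v(V-V_\rho)_+$, where $C_v$ depends on the solution. In $B_\rho(z)\setminus\{z\}$ we have the identity

$$V_\rho-V=\int_{B_\rho(z)}G_{B_\rho(z)}(\cdot,y)\,(F^\rho-F)(y)\,dy, \tag{3.3}$$

where $G_{B_\rho(z)}$ is the Green function of $-\Delta$ in the ball.

*Moving the spheres.* We claim that $V_\rho\ge V$ in $B_\rho(z)$ for all $\rho\le(K+3\theta)\tau$. By (3.3) this holds for $\rho\le(K-\theta)\tau$, and it is a closed condition on $\rho$.

If it holds at $\rho$, then $F^\rho\ge F$. Since $F\not\equiv0$, these two functions are not identical, so $V_\rho>V$. For $\rho'$ close to $\rho$, the set $Z=B_{\rho'}(z)\cap\{F>0,\ V>V_{\rho'}\}$ thus has small measure. By (3.3),

$$\sup_Z(V-V_{\rho'})\le CC_v|Z|^{2/N}\sup_Z(V-V_{\rho'}).$$

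Hence $Z$ is empty, $F^{\rho'}\ge F$, and $V_{\rho'}\ge V$. This proves the claim.

For $\rho\ge(K+2\theta)\tau$ we obtain $V(\bar x)\le CV(\bar x^*)$. As $z$ and $\rho$ vary, $\bar x^*$ covers a subset of $B$ of measure at least $c\tau^N$. Hence $V(\bar x)\le C\tau^{-N}\int_BV\le C\eta\tau$. Together with (3.2), this contradicts $v(\bar x)\ge b(\bar x)\ge c_1\tau$. ∎

## 4. Quantization with an unbounded number of bubbles

**Proposition 4.** *Consider a sequence of solutions of (3.1), indexed by integers $k\to\infty$, whose backgrounds have fixed constants $c_1,C_1$. Assume*

$$-\Delta b=\lambda b\ \text{ in }\{w>0\},\qquad M(g)\le Ck,\qquad L:=L(g)\le Ck^{1-N}.$$

*Then there are integers $n\ge0$ and bubbles $\tilde U_1,\dots,\tilde U_n$, centred in $\{w>0\}$, such that*

$$-o(L)\le M(g)-n\Lambda\le o(1),\qquad\Big\|v-\sum_{j=1}^nP\tilde U_j\Big\|_{H^1_0}\to0. \tag{4.1}$$

*If $g\ne0$ along the sequence, then $n\to\infty$, and for large $k$ the function $\partial_\nu w$ changes sign on a component of $\partial\Omega$.*

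*Proof.* All terms $o(\cdot)$ below are uniform in the point or peak considered. By Lemma 3, $d=o(1)$ on $\{w>0\}$, and $-\Delta w=w^p+\lambda w$ in this set.

**Step 1. A first Pohozaev bound.** Let $X$ be a $C^1$ vector field. Multiply $-\Delta v=g+\lambda v$ by $X\cdot\nabla v$ and use $g\nabla w=\nabla(g^q)/2^*$. This gives

$$\frac12\int_{\partial\Omega}(\partial_\nu v)^2X\cdot\nu+\int gX\cdot\nabla b=\int DX(\nabla v,\nabla v)-\int\operatorname{div}X\Big(\frac{|\nabla v|^2-\lambda v^2}2-\frac{g^q}{2^*}\Big). \tag{4.2}$$

Let $H=\int_{\partial\Omega}(\partial_\nu v)^2$. Taking for $X$ a fixed extension of $\nu$ gives $H\le Ck$.

For $x\in\Omega$, put $t=d(x)$ and $\mu_x=\int_{B_{t/2}(x)}g$. By (T1), $H\ge c\mu_x^2t^{1-N}$, and clearly $L\ge c\mu_xt$. Hence $(\mu_x^2t^{2-N})^{N+1}\le CH^NL^2\le Ck^{2-N}$. That is,

$$\int_{B_{d(x)/2}(x)}g=o\big(d(x)^m\big). \tag{4.3}$$

**Step 2. Peaks.** Call $x$ a *peak of scale $\delta$* if $\delta\le d(x)/2$ and $w(x)=\max_{B_\delta(x)}w=U_{\delta,x}(x)$. Let $D$ be the distance to the union of $\partial\Omega$ and the set of peaks. We claim that

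$$v\le CD^{-m}. \tag{4.4}$$

Otherwise, take points $x$ with $D(x)^mv(x)\to\infty$. Rescale $v$ at a maximum point of $(\frac12D(x)-|y-x|)^mv(y)$ in $B_{D(x)/2}(x)$. By (T2), the rescalings of $v$, and hence those of $w$, converge locally to a bubble. Its maximum produces a peak in $B_{D(x)/2}(x)$, which is impossible.

By (4.4), $0\le-\Delta v\le CD^{-2}v$. So $v$ satisfies a uniform Harnack inequality on the balls $B_{D(x)/2}(x)$.

**Step 3. Bounds near a peak.** Let $x_j$ be a peak of scale $\delta_j$. Put

$$\kappa_j=\delta_j^m,\qquad d_j=d(x_j),\qquad U_j=U_{\delta_j,x_j},\qquad r_j=\min\{d_j,(\kappa_j/d_j)^{1/(N-2)}\}.$$

In $B_{\delta_j}(x_j)$ we have $v\le C/\kappa_j$ and $b=o(1/\kappa_j)$. Harnack's inequality gives $w\ge c/\kappa_j$ in $B_{\delta_j/2}(x_j)$, so this ball carries $\int g\ge c\kappa_j$. By (4.3), $\delta_j=o(d_j)$. Therefore

$$(\delta_j/r_j)^{N-2}=\max\{\kappa_j^2d_j^{2-N},\kappa_jd_j\}=o(1). \tag{4.5}$$

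By (T1), $v\ge cU_j$ in $B_{d_j/2}(x_j)$. Since $b\le Cd_j$ there, we get $w\ge v/2\ge cU_j$ in $B_{3R_j}(x_j)$, where $R_j$ is a small fixed multiple of $r_j$. Now (T5) gives

$$w\le C/\kappa_j\ \text{ in }B_{R_j}(x_j),\qquad\min_{|y-x_j|=\rho}w\le C\kappa_j\rho^{2-N}\ \text{ for }\rho\le2R_j. \tag{4.6}$$

For the second bound we used that $w$ is superharmonic in $B_{3R_j}(x_j)$.

By (4.6) and (T2), $\kappa_jw(x_j+\delta_j\,\cdot)\to U_{1,0}$ in $C^2_{\rm loc}$. The only critical point of $U_{1,0}$ is nondegenerate. Hence $|x_i-x_j|/\delta_j\to\infty$ for every other peak $x_i$. In particular, the number $n$ of peaks satisfies $n\le CM(g)\le Ck$.

Define

$$s_j=\tfrac18\min\Big\{R_j,\ \min_{i\ne j}|x_i-x_j|\Big\},\qquad B_j=B_{s_j}(x_j),\qquad e_j=\delta_j/s_j=o(1).$$

The concentric balls $4B_j$ are disjoint, and $D(y)=|y-x_j|$ in $4B_j$. Harnack's inequality on spheres and (4.6) yield

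$$w\asymp v\asymp U_j\quad\text{in }3B_j. \tag{4.7}$$

By (2.3) and (4.5), we also have $\kappa_j^\gamma=o(e_j^{N-2})$.

**Step 4. The mass of one peak.** Put $f_j=g1_{B_j}$, $V_j=\Gamma*f_j$ and $\omega_j=w-V_j$. By (4.7), $V_j\le CU_j$. By dominated convergence, $\|f_j-U_j^p\|_q\to0$.

In $2B_j$ we have $-\Delta\omega_j=\lambda w+g1_{2B_j\setminus B_j}$, and $|\omega_j|\le C\kappa_js_j^{2-N}$ on $\partial(2B_j)$. Potential estimates give

$$\kappa_j\delta_j\sup_{B_j}|\nabla\omega_j|\le C(e_j^{N-1}+\kappa_j^\gamma),\qquad\|\omega_j\|_{L^{2^*}(B_j)}\le C(e_j^m+\kappa_j^{\gamma/2})\le Ce_j^m. \tag{4.8}$$

Here the source $\lambda w$ contributes at most $C\delta_j^{1-m}$ to the gradient, with an extra factor $|\log\delta_j|$ if $N=3$. It contributes at most $C\|w\|_{L^2(2B_j)}$ to the $L^{2^*}$ norm.

Take $x_j$ as the origin. The homogeneity of $\Gamma$ gives $\int f_j(mV_j+y\cdot\nabla V_j)=0$. The divergence theorem gives

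$$\int f_j(mw+y\cdot\nabla w)=\frac{s_j}{2^*}\int_{\partial B_j}w^{2^*}=O(e_j^N).$$

Subtract these identities, and use $\int f_j|y|\le C\kappa_j\delta_j$ and (4.8). We obtain

$$\Big|\int f_j\omega_j\Big|\le C(e_j^{N-1}+\kappa_j^\gamma)=o(e_j^{N-2}). \tag{4.9}$$

Since $M(f_j)=\int f_jV_j+\int f_j\omega_j$ and $M(f_j)\to\Lambda$, inequality (2.1) gives

$$M(f_j)\ge\Lambda-C(e_j^{N-1}+\kappa_j^\gamma). \tag{4.10}$$

By (4.8) and $V_j\le CU_j$, we have $\|V_j^p-f_j\|_q\le Ce_j^m$. So (T4) provides a bubble $\tilde U_j$ with

$$\|f_j-\tilde U_j^p\|_q+|M(f_j)-\Lambda|\le Ce_j^m. \tag{4.11}$$

Its scale is $(1+o(1))\delta_j$ and its centre is $x_j+o(\delta_j)$.

We next show that $s_j\asymp r_j$. This is clear unless $8s_j=|x_i-x_j|<R_j$ for some $i$. In that case (4.6) gives $\kappa_i\ge c\kappa_j$. Hence, in $B_j$,

$$\omega_j\ge\mathcal Gf_i-(V_j-\mathcal G_0f_j)-b\ge c\kappa_js_j^{2-N}-C\kappa_jr_j^{2-N}.$$

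Comparing with (4.9) gives $s_j\ge cr_j$. Consequently

$$E:=\sum_je_j^{N-2}\asymp\sum_j\big(\kappa_jd_j+\kappa_j^2d_j^{2-N}\big). \tag{4.12}$$

**Step 5. Away from the peaks.** We claim that $v(x)=o(d(x)^{-m})$ whenever $w(x)>0$ and $x\notin\bigcup\frac12B_j$.

If $D(x)\ge d(x)/20$, then $v\ge c\,v(x)$ in $B_{d(x)/40}(x)$, and the claim follows from (4.3).

Otherwise $D(x)=|x-x_j|\ge s_j/2$ for some $j$, and $d_j\asymp d(x)$. Harnack's inequality and superharmonicity give $v\ge c\,v(x)$ in $B_{2D(x)}(x)$. This ball contains $\frac12B_j$, so $v(x)\le C\kappa_jr_j^{2-N}=o(d_j^{-m})$. The claim is proved.

Let $O=\Omega\setminus\bigcup B_j$. Choose a cutoff $\chi$ equal to $0$ on each $\frac12B_j$ and to $1$ on $O$, with $|\nabla\chi|\le C/s_j$ in $B_j$. Then

$$\int\big(|\nabla(\chi v)|^2-\lambda(\chi v)^2\big)=\int\chi^2gv+\int|\nabla\chi|^2v^2\le o(1)\int\frac{(\chi v)^2}{d^2}+CE .$$

Hardy's inequality and $\lambda<\lambda_1$ give

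$$\int_O\Big(|\nabla v|^2+\frac{v^2}{d^2}\Big)\le CE,\qquad\int_O(gv+g^q+gd)=o(E),\qquad\int_Og\le CE. \tag{4.13}$$

The last bound uses $g\le Cv^2d^{-m(p-2)}$ in $O$, together with $0<m(p-2)<2$.

**Step 6. Summation.** Take a fixed extension of $\nu$, and modify it in each $2B_j$ so that it is constant on $B_j$. The resulting field $X$ has $|DX|\le C$ and differs from the original by $o(1)$. From (4.2), (2.5) and (4.13),

$$H=(2+o(1))\int g\beta+O(E).$$

Put $H_j=\kappa_j^2d_j^{1-N}$ and $L_j=\kappa_jd_j$. By (T1), $|\partial_\nu v(z)|\ge c\sum_j\kappa_jd_j|z-x_j|^{-N}$, so $\sum H_j\le CH$. Also $\sum L_j\le CL$ and $\sum\kappa_j\le C\int g$. Since $d_j=o(1)$, (4.12) gives $E=o(H+\int g)$. Using (4.13) once more, we conclude that

$$H=(2+o(1))\int g\beta\asymp\sum_j\kappa_j. \tag{4.14}$$

Now use the identities $\kappa_j^{N+1}=H_jL_j^{N-1}$ and $(\kappa_j^2d_j^{2-N})^{N+1}=H_j^NL_j^2$. Hölder's inequality gives $H\le C(nHL^{N-1})^{1/(N+1)}$, and then

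$$H^N\le CnL^{N-1},\qquad E\le Cn^{\frac1{N+1}}L,\qquad\sum_j\kappa_j^\gamma\le C\Big(n^{\frac1{N(N+1)}}L^{\frac{N-1}N}\Big)^\gamma. \tag{4.15}$$

The last estimate uses $\gamma N\ge N+1$.

Insert $n\le Ck$ and $L\le Ck^{1-N}$. The last sum in (4.15) is at most $CLk^{-3/16}$, $CLk^{-17/20}$ and $CLk^{-2/9}$ for $N=3,4,5$ respectively. Moreover $H\to0$, and

$$\sum_je_j^{N-1}\le E^{\frac{N-1}{N-2}}=o(L),\qquad\sum_je_j^m\le(nE)^{1/2}\to0 .$$

The first part of (4.1) now follows from (4.10), (4.11) and (4.13). For the second part, write

$$v-\sum P\tilde U_j=\mathcal G_0\Big(g-\sum\tilde U_j^p\Big)+\lambda\mathcal G_0v .$$

We have $\|g-\sum\tilde U_j^p\|_q\to0$ by (4.11) and (4.13), and $\|v\|_2^2\le C(E+\sum\kappa_j^\gamma)\to0$. This proves (4.1).

**Step 7. The number of peaks diverges.** From now on $g\ne0$, so $n\ge1$ by (4.13). Suppose that $n$ is bounded along a subsequence. Then $E\le CL$ by (4.15), and we may assume that the peaks converge to a finite set $\Sigma\subset\partial\Omega$.

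Choose a smooth field $X$, tangent to $\partial\Omega$, with $X=0$ and $DX=\mathrm{Id}$ on $\Sigma$. Modify it in $2B_j$ so that it equals $X(x_j)+(x-x_j)$ on $B_j$. This changes $DX$ by $o(1)$ and $X$ by $o(d)$. Combining (4.2) with $\int|\nabla v|^2=\int(g^q+gb+\lambda v^2)$ gives

$$\int g\,(X\cdot\nabla b+mb)=\lambda\int v^2+O\Big(\int|DX-\mathrm{Id}|\,(|\nabla v|^2+v^2+g^q)\Big).$$

By (2.5), $X\cdot\nabla b\ge0$ on each $B_j$, and $|X\cdot\nabla b|\le Cd$ everywhere. By (4.13), the left side is at least $cL-o(E)$.

To bound the right side, write $v=\sum\mathcal Gf_j+\mathcal G(g1_O)$. By (2.3) and (4.13), $\int v^2=o(E)$. In the same way, $\int|\nabla v|^2=o(E)$ outside any fixed neighbourhood of $\Sigma$. Near $\Sigma$ the matrix $DX-\mathrm{Id}$ is small, and it vanishes on the $B_j$. By (4.13), the right side is therefore $o(E)$. This contradicts $E\le CL$.

**Step 8. The normal derivative.** Let $\hat\beta$ solve $-\Delta\hat\beta=\lambda\hat\beta$ with boundary values $|\partial_\nu b|$. These data are uniformly Hölder continuous, so $\hat\beta=\beta+o(1)$ on $\{g>0\}$. Green's formula and (4.14) give

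$$\int_{\partial\Omega}|\partial_\nu v|^2=(2+o(1))\int g\hat\beta=(2+o(1))\int_{\partial\Omega}|\partial_\nu v|\,|\partial_\nu b| .$$

So $|\partial_\nu v|>|\partial_\nu b|$ somewhere. Since $H\to0$, the opposite inequality holds somewhere on every component of $\partial\Omega$. ∎

## 5. The linking

Fix $\bar r>0$ with $0<\Lambda_0-2\bar r$ and $\Lambda_0+2\bar r<\Lambda$. Then fix $\vartheta_0>0$ with $(1+\vartheta_0)(\Lambda_0+2\bar r)^{2/N}<S$.

**Lemma 5.** *Let $h\ge0$ and $a=\mathcal Gh$. Suppose $|M(h)-\Lambda_0|\le2\bar r$ and $h^{1/p}\le(1+\vartheta_0)a$. Then $a+\mu\phi$ is a background for every $\mu\in[0,1]$, with uniform constants. In particular, $a\ge c_2\phi$ for a uniform $c_2\in(0,1]$.*

*Proof.* We have $-\Delta a\le(W+\lambda)a$ with $W=(1+\vartheta_0)h^{1-1/p}$, and $\|W\|_{N/2}$ is bounded by a constant smaller than $S$. Test with $a\min(a,T)^{2s}$ for a small fixed $s>0$, and let $T\to\infty$. This bounds $a$ in $L^{2^*(1+s)}$.

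Since $h\le Ca^p$, the usual bootstrap bounds $a$ in $C^1(\bar\Omega)$. Thus $a+h\le Cd$. The lower bound on $M(h)$ then gives $\int hd\ge c$, and (T1) gives $a\ge cd$. ∎

Use these constants to fix $t_0$ and $A$ in Lemma 3. On the cone

$$\mathcal C=\{(h,g)\in L^q(\Omega)\times L^q(A):h\ge0,\ g\ge0\}$$

consider the $C^1$ functional and the levels

$$I(h,g)=\tfrac1qM(h)+\tfrac1qM(g)-\tfrac12Q(h-g),\qquad I_k=\frac{\Lambda_0+k\Lambda}N .$$

### 5.1. Test functions

Fix a ground state $u_0$. Let $t=T/k$ and $\kappa_*=T'k^{1-N}$, where $T,T'$ are chosen below. The parameters are $y\in(\partial\Omega)^k$, $\kappa=\delta^m\in(0,\kappa_*]$, and $\alpha=(\alpha_0,\dots,\alpha_k)$ with $|\alpha_j-1|\le\bar r/\Lambda$. With $x_j=y_j-t\nu(y_j)$, define $z(y,\alpha,\kappa)=(h,g)$ by

$$h=\alpha_0^{1/q}u_0^p,\qquad g=\Big(\sum_{j=1}^kg_j^q\Big)^{1/q},\qquad g_j=\alpha_j^{1/q}\,U_{\delta,x_j}^p1_{B_{t/2}(x_j)} .$$

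Call $y$ *crowded* if there are at least $k/4$ disjoint pairs $\{i,j\}$ with $|y_i-y_j|\le C_2/k$. The constant $C_2$ depends only on $\Omega$ and is fixed in §5.3. Let $\mathcal T$ be the set of all $z(y,\alpha,\kappa)$ with $y$ crowded.

**Lemma 6.** *There are $T,T',C_3$ such that the following hold on $\mathcal T$ for large $k$, with $\epsilon_k=C_3k^{1-N}$.*

- *$I\le I_k+C\kappa\le I_k+\epsilon_k$, and $L(g)\le C\epsilon_k$.*
- *$I\le I_k$ if $\kappa=\kappa_*$, or if some $|\alpha_j-1|=\bar r/\Lambda$, or if two of the $y_j$ coincide.*

*Proof.* We have $M(g)\le\Lambda\sum_{j\ge1}\alpha_j$. On $B_{t/2}(x_j)\times B_{t/2}(x_j)$ we have $G\ge\Gamma-Ct^{2-N}$, so $Q(g_j)\ge\alpha_j^{2/q}\Lambda-C\kappa^2t^{2-N}$. Since $g\le\sum g_j$, we also have $Q(h,g)+L(g)\le Ck\kappa t$.

Let $f=(\sum f_l^q)^{1/q}$ with $f_l\ge0$. Since $q<2$, the Cauchy–Schwarz inequality gives $f(x)f(x')\ge\sum f_l(x)f_l(x')$. Hence $Q(f)\ge\sum Q(f_l)$.

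For a pair $f=(g_i^q+g_j^q)^{1/q}$ there is a definite gain. If $x\in B_\delta(x_i)$ and $x'\in B_\delta(x_j)$, the ratios $s=g_j(x)/g_i(x)$ and $s'=g_i(x')/g_j(x')$ are bounded. The continuous function $(1+s^q)^{1/q}(1+s'^q)^{1/q}-s-s'$ is strictly positive on $[0,\infty)^2$. Therefore

$$f(x)f(x')-g_i(x)g_i(x')-g_j(x)g_j(x')\ge c\,g_i(x)g_j(x').$$

If $|y_i-y_j|\le C_2/k$ and $T\ge C_2$, then (T1) gives

$$Q(f)\ge Q(g_i)+Q(g_j)+c\kappa^2(|x_i-x_j|+\delta)^{2-N}. \tag{5.1}$$

Group the indices into close pairs and singletons. Since $\frac\alpha q-\frac12\alpha^{2/q}\le\frac1N-c(\alpha-1)^2$ in our range, we obtain

$$I\le I_k-c\sum_j(\alpha_j-1)^2+CT\kappa-(c-CT^{2-N})k^{N-1}\kappa^2,$$

with $c,C$ independent of $T$ and $T'$. Choose $T$ large, then $T'$ large, then $k$ large. This proves everything except the case $y_i=y_j$. In that case the gain in (5.1) is a positive constant, while all positive error terms are $O(k^{1-N})$. ∎

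### 5.2. A lower bound

In §5.2 and §5.3 the integer $k$ is fixed, and constants other than $C_2$ may depend on it.

Let $\mathcal P$ be a compact set of $k$-tuples $\zeta=(\zeta_j)$ of distinct points of $\partial\Omega$. Fix $\varrho>0$ so small that the cylinders $A_j=\{x\in A:|\pi(x)-\zeta_j|<\varrho\}$ are uniformly separated and their bases are graphs over the tangent spaces $T_{\zeta_j}\partial\Omega$. Put $A_0=A\setminus\bigcup_{j\ge1}A_j$. Let $\top$ denote orthogonal projection onto $T_{\zeta_j}\partial\Omega$. Define

$$\mathcal F(\zeta;h,g)=\Big(M(h)-\Lambda_0,\ \Big(\int_{A_j}g^q-\Lambda\Big)_{j\ge1},\ \Big(\int_{A_j}(\pi(x)-\zeta_j)^\top g^q\Big)_{j\ge1}\Big),$$

$$\sigma(\zeta;h,g)=L(g)+\int_{A_0}g^q .$$

Both maps are continuous on $\mathcal P\times\mathcal C$.

**Lemma 7.** *There is $c_*>0$ such that $\mathcal F=0$ and $\sigma\le c_*$ imply $I\ge I_k+c_*\sigma$.*

*Proof.* Otherwise there is a sequence with $\mathcal F=0$, $\sigma\to0$ and $I\le I_k+o(\sigma)$. Write $g_j=g1_{A_j}$, $v_j=\mathcal Gg_j$, $M_0=M(g_0)$ and $L=L(g)$. With sums over indices $\ge1$,

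$$\begin{aligned}2(I-I_k)={}&(\Lambda_0-Q(h))+2Q(h,g)+\sum_j(\Lambda-Q(g_j))+\tfrac2qM_0\\&-Q(g_0)-2\sum_jQ(g_0,g_j)-\sum_{i\ne j}Q(g_i,g_j).\end{aligned} \tag{5.2}$$

Here $Q(h)\le\Lambda_0$ and $Q(g_0)=o(M_0)$ by (2.1). Also $Q(g_i,g_j)\le CL^2$ by (T1), and $Q(g_0,g_j)=o(1)$.

Let $\mathcal D_j=\|\nabla v_j\|_2^2-S\|v_j\|_{2^*}^2\ge0$. We have $\|g_j\|_q=(\Lambda S)^{1/2}$ and $Q(g_j)=2\int g_jv_j-\|\nabla v_j\|_2^2+\lambda\|v_j\|_2^2$. Hölder's inequality gives

$$\Lambda-Q(g_j)\ge\mathcal D_j+\big(\Lambda^{1/2}-S^{1/2}\|v_j\|_{2^*}\big)^2-\lambda\|v_j\|_2^2. \tag{5.3}$$

Since $L\to0$, we have $g_j\rightharpoonup0$ and $\|v_j\|_2\to0$. So (5.2) and (5.3) force

$$Q(h)\to\Lambda_0,\qquad Q(g_j)\to\Lambda,\qquad\mathcal D_j\to0,\qquad S\|v_j\|_{2^*}^2\to\Lambda .$$

By (2.2) and $\Lambda_0<\Lambda$, no subsequence of $h$ tends weakly to $0$. Thus $\int hd\ge c$, and $Q(h,g)\ge cL$.

By (T3), $v_j=(1+o(1))U_j+\xi_j$, where $U_j=U_{\delta_j,x_j}$ and $\|\nabla\xi_j\|_2^2\le C\mathcal D_j$. Then $\int g_jU_j\to\Lambda=\|g_j\|_q\|U_j\|_{2^*}$. Uniform convexity gives $\|g_j-U_j^p\|_q\to0$.

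Since $g_j$ vanishes outside $\Omega$, it follows that $x_j\in\Omega$ and $\delta_j=o(d(x_j))$. The last component of $\mathcal F=0$ gives $\pi(x_j)-\zeta_j\to0$. Hence $x_j$ stays away from $A_0$.

Integrating $g_j$ over $B_{\delta_j}(x_j)$ gives $L\ge c\kappa_jd(x_j)$. Since $v_j=0$ outside $\Omega$,

$$C\mathcal D_j\ge\int_{\mathbb R^N\setminus\Omega}|\nabla U_j|^2\ge c\kappa_j^2d(x_j)^{2-N}.$$

By (2.3), $\kappa_j^2\le\kappa_j^\gamma=o(L+\mathcal D_j)$.

Next, $\|\xi_j\|_{L^1(\Omega)}\le C(L+\kappa_j)$. Interpolating between $L^1$ and $L^{2^*}$ gives $\|\xi_j\|_{L^2(\Omega)}^2=o(L+\mathcal D_j)$. With (2.3), this shows $\|v_j\|_2^2=o(L+\mathcal D_j)$. Finally,

$$Q(g_0,g_j)\le M_0^{1/q}\|v_j\|_{L^{2^*}(A_0)}\le CM_0^{1/q}\big(\kappa_j+\mathcal D_j^{1/2}\big)=o(M_0+L+\mathcal D_j).$$

Inserting these bounds in (5.2) and (5.3) gives $I-I_k\ge c(L+M_0)=c\sigma$, a contradiction. ∎

### 5.3. The topological obstruction

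Triangulate $\partial\Omega$ smoothly. Send the vertices to points in general position in $\mathbb R^{N-2}$ and extend affinely. The resulting map $\Phi:\partial\Omega\to\mathbb R^{N-2}$ has full rank on each top-dimensional simplex.

Each fibre of $\Phi$ is a union of boundedly many arcs of bounded length. For large $k$ it can thus be split into at most $k/2$ sets of diameter at most $C_2/k$, where $C_2=C_2(\Omega)$. By the pigeonhole principle, **$y$ is crowded whenever $\Phi(y_1)=\dots=\Phi(y_k)$.**

**Lemma 8.** *Let $k=2^\ell$ be large. There is $\eta>0$ with the following property. If $\Psi_s:\mathcal C\to\mathcal C$, $0\le s\le1$, is a homotopy with $\Psi_0=\mathrm{id}$ and $I\circ\Psi_s\le I$, then $\sup_{\mathcal T}I\circ\Psi_1\ge I_k+2\eta$.*

*Proof.* In one top-dimensional simplex choose affine coordinates whose range contains the unit ball of $\mathbb R^{N-1}$. After an affine change of the target, we can arrange that $\Phi$ forgets the last coordinate.

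Label $k$ points by the words $j\in\{\pm1\}^\ell$. For each of the $k-1$ words $\omega$ of length less than $\ell$, choose $\theta_\omega\in\mathbb S^{N-2}$, and put

$$\zeta_j=\sum_{i=1}^\ell4^{-i}j_i\,\theta_{(j_1,\dots,j_{i-1})} .$$

These points are distinct. The tuples $\zeta$ form a compact manifold $\mathcal P\cong(\mathbb S^{N-2})^{k-1}$. The automorphism group $\mathcal W$ of the binary tree has order $2^{k-1}$, and it acts freely on $\mathcal P$ by permuting labels.

The map $(\Phi\theta_\omega)_\omega\mapsto(\Phi\zeta_j)_j$ is a linear isomorphism onto the tuples with zero sum. So the $\Phi(\zeta_j)$ all coincide exactly when every $\theta_\omega=\pm(0,\dots,0,1)$. These $2^{k-1}$ solutions are nondegenerate and form a single $\mathcal W$-orbit. Let $\zeta^*$ be one of them.

Let $\mathcal X$ be the manifold of all $(\zeta,y,\alpha,\kappa)$ such that $\zeta\in\mathcal P$, the $y_j$ are distinct, $|\alpha_j-1|<\bar r/\Lambda$ and $0<\kappa<\kappa_*$. Write $z=z(y,\alpha,\kappa)$. For a small $\sigma_0\in(0,c_*]$, consider the system

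$$\Phi(y_j)=\frac1k\sum_i\Phi(y_i)\ \text{ for all }j,\qquad\mathcal F(\zeta;\Psi_sz)=0,\qquad\sigma(\zeta;\Psi_sz)=\sigma_0. \tag{5.4}$$

The number of independent equations is $(N-2)(k-1)+(k+1)+(N-1)k+1=\dim\mathcal X$.

The group $\mathcal W\times\mathfrak S_k$ acts freely on $\mathcal X$, with $\mathfrak S_k$ permuting the pairs $(y_j,\alpha_j)$, and the system is equivariant. It therefore defines a homotopy of sections of a vector bundle over the quotient manifold. The rank of this bundle equals the dimension of the base.

Put $\eta=c_*\sigma_0/2$. At a solution of (5.4), $y$ is crowded, and Lemma 7 gives

$$I(z)\ge I(\Psi_sz)\ge I_k+2\eta .$$

By Lemma 6, the solutions stay in a compact subset of $\mathcal X$ that does not depend on $s$. Hence the mod 2 count of zeros in the quotient is independent of $s$. It suffices to show that this count is $1$ at $s=0$ when $\sigma_0$ is small.

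At $s=0$, solutions satisfy $\kappa\le CL(g)\le C\sigma_0$. As $\sigma_0\to0$, the measures $g^q\,dx$ converge along subsequences to a sum of point masses $\Lambda\alpha_i$ at the points $x_i$. Each of the $k$ disjoint closed cylinders must contain one of the $x_i$, and hence exactly one. The equation $\mathcal F=0$ then forces $y$ to be a permutation of $\zeta$, and $\alpha=\mathbf 1$.

So, for small $\sigma_0$, all solutions have $(\zeta,y,\alpha)$ in the orbit of a fixed small neighbourhood $\mathcal O$ of $(\zeta^*,\zeta^*,\mathbf 1)$. On $\bar{\mathcal O}$ we have $\sigma\asymp\kappa$, because the mass outside the cylinders is $O(\delta^N)$. As $\kappa\to0$, the other equations converge uniformly on $\bar{\mathcal O}$ to

$$\Phi(y_j)-\frac1k\sum_i\Phi(y_i)=0,\quad\Lambda_0(\alpha_0-1)=0,\quad\Lambda(\alpha_j-1)=0,\quad\Lambda\alpha_j(y_j-\zeta_j)^\top=0 .$$

This system has exactly one zero in $\bar{\mathcal O}$, and that zero is nondegenerate. On $\mathcal O\times(\sigma_0/C,C\sigma_0)$, deform (5.4) linearly to this system together with the equation $\kappa=\sigma_0$. No zero meets the boundary, so the local degree is $\pm1$. ∎

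## 6. Proof of Theorem 1

Let $k$ be a large power of two, and write $\epsilon=\epsilon_k$. Fix $C_4>5/c_2$, independent of $k$, such that $L\le C_4\epsilon$ on $\mathcal T$. Choose $C^1$ functions $\Theta,\Xi\ge0$ as follows.

- $\Theta=0$ on $[0,C_4\epsilon]$, $\Theta>\epsilon$ on $[(C_4+4/c_2)\epsilon,\infty)$, and $0\le\Theta'\le c_2/2$.
- $\Xi(x)=0$ if $|x-\Lambda_0|\le\bar r$, $\Xi(x)>\epsilon$ if $|x-\Lambda_0|\ge2\bar r$, and $|\Xi'|\le2\epsilon/\bar r$.

The penalty $\Pi(h,g)=\Theta(L(g))+\Xi(M(h))$ vanishes on $\mathcal T$. On the closed set

$$\mathcal S=\{z\in\mathcal C:\ I\ge I_k+\eta,\ \ I+\Pi\le I_k+\epsilon\}$$

we have $\Pi\le\epsilon$. Hence $L(g)\le C\epsilon$ and $|M(h)-\Lambda_0|\le2\bar r$ on $\mathcal S$.

**Step 1. A Palais–Smale sequence.** We claim that there are $z_i=(h_i,g_i)\in\mathcal S$ and $s_i\in[0,1]$ with

$$\sup\big\{(I+s_i\Pi)'(z_i)[z_i-z']:\ z'\in\mathcal C,\ \|z'-z_i\|\le1\big\}\to0. \tag{6.1}$$

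Otherwise this supremum exceeds some $2\theta>0$ for all $z\in\mathcal S$ and $s\in[0,1]$. By separation of convex sets in $\mathbb R^2$, each $z\in\mathcal S$ then has a single $z'$ for which both $I'(z)[z'-z]$ and $(I+\Pi)'(z)[z'-z]$ are less than $-\theta$.

Glue the fields $x\mapsto z'-x$ by a locally Lipschitz partition of unity, and cut off away from $\mathcal S$. This gives a bounded field whose forward flow preserves $\mathcal C$. Along the flow, $I$ and $I+\Pi$ do not increase, and they decrease at rate at least $\theta$ on $\mathcal S$. In time $\epsilon/\theta$ the flow takes $\mathcal T$ into $\{I\le I_k+\eta\}$. This contradicts Lemma 8.

**Step 2. Its limit.** Here $k$ is fixed, $i\to\infty$, and we pass to subsequences freely. We have $I(z)-\frac12I'(z)[z]=\frac1N(M(h)+M(g))$, and $\Pi'(z)[z]=O(\epsilon)$ on $\mathcal S$. Taking $z'$ proportional to $z_i$ in (6.1) gives $M(h_i)+M(g_i)\le Ck$ for large $i$.

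Put $a_i=\mathcal Gh_i$, $v_i=\mathcal Gg_i$, $\vartheta_i=s_iq\,\Xi'(M(h_i))$ and $\mu_i=s_i\Theta'(L(g_i))$. Define

$$h_i^*=(1+\vartheta_i)^{-p}(a_i-v_i)_+^p,\qquad g_i^*=1_A(v_i-a_i-\mu_i\phi)_+^p .$$

Apply (6.1) in the direction from $z_i$ to $(h_i^*,g_i^*)$. This gives $\int(g_i^{1/p}-(g_i^*)^{1/p})(g_i-g_i^*)\to0$, and likewise for $h_i$. Hence $\|h_i-h_i^*\|_q+\|g_i-g_i^*\|_q\to0$.

We may therefore assume that $(h_i,g_i)\to(h,g)$ weakly and almost everywhere. With $a=\mathcal Gh$ and $v=\mathcal Gg$, the limit satisfies

$$(1+\vartheta)h^{1/p}=(a-v)_+,\qquad g=1_A(v-a-\mu\phi)_+^p, \tag{6.2}$$

where $\vartheta=\lim\vartheta_i=O(\epsilon)$ and $\mu=\lim\mu_i\in[0,c_2/2]$.

The sequence $h_i$ converges strongly. Indeed, let $\tau=\lim M(h_i-h)$. By the Brezis–Lieb lemma, $\tau=\lim M(h_i)-M(h)\le\Lambda_0+2\bar r$. We have

$$(1+\vartheta_i)M(h_i)=Q(h_i)-\int h_iv_i+o(1).$$

Subtract the same identity for the limit. Fatou's lemma and (2.2) give $(1+\vartheta)\tau\le\tau(\tau/\Lambda)^{2/N}$. For large $k$ this forces $\tau=0$.

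For $g_i$, put $Z_i=v_i-v\rightharpoonup0$. The Brezis–Lieb splitting gives $g_i-g=1_A(Z_i)_+^p+o(1)$ in $L^q$. Hence $-\Delta Z_i=1_A(Z_i)_+^p+o(1)$ in $L^q$.

A nonzero profile of $Z_i$ in (T6) is thus a positive finite-energy solution of one of three problems, where $\mathbb H$ is a half-space:

- $-\Delta Z=Z^p$ in $\mathbb R^N$;
- $-\Delta Z=Z^p$ in $\mathbb H$, with $Z=0$ on $\partial\mathbb H$;
- $-\Delta Z=1_{\mathbb H}Z^p$ in $\mathbb R^N$.

Multiply by the derivative of $Z$ normal to $\partial\mathbb H$ and integrate. In the second case this gives $\int_{\partial\mathbb H}|\nabla Z|^2=0$, and in the third it gives $\int_{\partial\mathbb H}Z^{2^*}=0$. These contradict Hopf's lemma and positivity, respectively.

So the profiles are bubbles, and their number $n'$ is finite. It follows that $M(g_i)-M(g)$ and $Q(g_i)-Q(g)$ both tend to $n'\Lambda$. Therefore

$$I_k+\eta\le I(h,g)+n'\Lambda/N\le I_k+\epsilon .$$

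Using (6.2) to compute $I(h,g)$, and writing $L=L(g)$, we obtain

$$0<\big(M(h)-\Lambda_0\big)+\big(M(g)-(k-n')\Lambda\big)-\tfrac N2\big(\vartheta M(h)+\mu L\big)\le N\epsilon. \tag{6.3}$$

**Step 3. The penalties are inactive.** Now let $k\to\infty$. By Lemma 5, $b=a+\mu\phi$ is a background. By Lemma 3, the factor $1_A$ in (6.2) can be dropped, and $\psi=0$ on $\{v>b\}$. On this set $h=0$ as well, so $-\Delta b=\lambda b$ there. Proposition 4 therefore applies.

From (4.1) and (6.3),

$$M(h)-\Lambda_0+(n+n'-k)\Lambda=o(1).$$

Since $|M(h)-\Lambda_0|\le2\bar r<\Lambda$, we get $n=k-n'\le k$ and $M(h)\to\Lambda_0$. Thus $\Xi'(M(h))=0$, and so $\vartheta=0$.

The first equation of (6.2) and (2.1) now give

$$M(h)+Q(h,g)=Q(h)\le M(h)\big(M(h)/\Lambda_0\big)^{2/N}.$$

Since $Q(h,g)=\int ga\ge c_2L$, it follows that $M(h)-\Lambda_0\ge(\frac N2-o(1))c_2L$. Insert this bound, together with $M(g)-n\Lambda\ge-o(L)$ and $\mu\le c_2/2$, in (6.3). We get

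$$\big(\tfrac14c_2-o(1)\big)L\le\epsilon .$$

Hence $L<C_4\epsilon$ for large $k$, and so $\mu=0$.

Put $u_k=a-v=\mathcal G(h-g)$. Then $h=(u_k)_+^p$ and $g=(u_k)_-^p$, so **$u_k$ solves (1.1)**. Inequality (6.3) is statement 2 of the theorem.

The functions $a$ are precompact in $C^1(\bar\Omega)$, and $v\to0$ in $L^1$. Along a subsequence, $a$ therefore converges to a positive solution with $\int u_0^{2^*}=\Lambda_0$. This is a ground state, which we again denote by $u_0$.

**Step 4. The solutions change sign.** Suppose $g=0$ for infinitely many $k$. Then, along a subsequence, the $u_k$ are positive solutions tending to a ground state $u_0$ in $C^1(\bar\Omega)$, and $J(u_k)>J(u_0)$. We exclude this by analyticity, following an idea of Dancer.

Work in the Banach space $\{u:u/d\in L^\infty\}$. Since $u_0\ge cd$, the map $u\mapsto u-\mathcal G\big(d^p(u/d)^p\big)$ is real-analytic near $u_0$. Its derivative is the identity minus a compact operator. The function $\int u^{2^*}$, which equals $NJ(u)$ on solutions, is also analytic.

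By Lyapunov–Schmidt reduction, the solutions near $u_0$ form a finite-dimensional real-analytic set. The curve selection lemma gives an analytic arc of solutions starting at $u_0$ on which $J$ is not constant. By the equation, this arc is $C^1$ in $H^1_0$. But $J$ is constant along any $C^1$ arc of critical points. So $g\ne0$ for large $k$.

**Step 5. Conclusion.** Statement 1 follows from Proposition 4 and $a\to u_0$. Statement 3 follows from Lemma 3 and $L\le Ck^{1-N}$.

By the definition of $S_\lambda$, every nodal domain carries $\int|u_k|^{2^*}\ge\Lambda_0$. Since $\int(u_k)_+^{2^*}\to\Lambda_0$, there is exactly one positive nodal domain. By Proposition 4, $\partial_\nu u_k$ changes sign on a component of $\partial\Omega$. Hence $u_k$ vanishes somewhere on every nearby parallel hypersurface. This proves statement 4. ∎

## 7. Proof of Theorem 2

Let $\mathsf O_k$ be the product of the dihedral group of order $2k$, acting on the first two coordinates, with $O(N-2)$. Take $\psi$ radial. The ground state is radial by the Gidas–Ni–Nirenberg theorem. We work in the $\mathsf O_k$-invariant part of $\mathcal C$.

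Let $y=\zeta$ be a fixed invariant regular $k$-gon on $\partial\Omega$, and take $\alpha_1=\dots=\alpha_k$. This $y$ is crowded if $C_2\ge2\pi$, so Lemmas 6 and 7 apply for every large $k$.

The barycentre components of $\mathcal F$ vanish by symmetry. In place of (5.4) there remain three real equations in $(\alpha_0,\alpha_1,\kappa)$. Their degree is $\pm1$, by the last paragraph of the proof of Lemma 8. Section 6 applies unchanged, because $h_i^*$ and $g_i^*$ are invariant.

We obtain an invariant solution whose set of peaks is invariant, lies near $\partial\Omega$, and has between $1$ and $k$ elements. Since $N\ge4$, points outside the plane of the first two coordinates have infinite orbits. So the peaks form a regular $k$-gon in that plane. They have a common value $\kappa_j=\kappa$ and a common distance $d_j=t$ to the boundary.

By (4.11) and the symmetry of $f_j$, the centre of $\tilde U_j$ lies within $Ce_j^m\delta_j$ of the line $\mathbb Rx_j$. The bubbles $\tilde U_j$ can therefore be chosen symmetrically.

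It remains to find the rates. In the notation of Section 4,

$$\omega_j=\sum_{i\ne j}\mathcal Gf_i+\mathcal G(g1_O)+(\mathcal G-\mathcal G_0)f_j-(V_j-\mathcal G_0f_j)-b .$$

Multiply by $f_j$, integrate and sum over $j$.

- The left side gives $o(E)$, by (4.9).
- The second term on the right gives at most $\int_Ogv=o(E)$.
- The third gives $\lambda\sum_j\int\mathcal Gf_j\,\mathcal G_0f_j\le C\sum_j\kappa_j^\gamma=o(E)$.
- The last two give at most $-cE$. Here we use $b\ge c_1d$ and the explicit Green function of the ball, which satisfies $\Gamma-G_0\ge ct^{2-N}$ on $B_j\times B_j$.

Hence $cE\le\sum_{i\ne j}Q(f_i,f_j)$. By (T1), (4.12) and $N\ge4$,

$$\kappa t+\kappa^2t^{2-N}\le C\kappa^2\min\{k^{N-2},\,t^2k^N\}.$$

This gives $t\ge c/k$ and $\kappa\ge c\,t\,k^{2-N}$. On the other hand, $k\kappa t\le CL\le Ck^{1-N}$. Together these yield $t\asymp1/k$ and $\kappa\asymp k^{1-N}$, which are the stated rates. ∎
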